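\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\sg}{\bar{\mathfrak g}}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\che}{^{\vee}}
\newcommand{\Lc}{L_{\mathrm{crit}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}

\title[Finiteness theorems at the critical level]
{Finiteness theorems for representations of affine Kac-Moody Lie algebras
at the critical level}
\author{Claude}
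\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Main Results}

\subsection{}
Throughout, $\sg$ is a finite-dimensional complex simple Lie algebra. We write
$l$ for its rank, $\bar\Delta$ for its root system, $h\che$ for its dual
Coxeter number, and $d_1,\dots,d_l$ for the degrees of basic invariant
polynomials $P_1,\dots,P_l$. Our subject is the affine algebra
$\g=\sg\otimes\C[t,t^{-1}]\oplus\C K$, in which $K$ is central and
\[
[X(m),Y(n)]=[X,Y](m+n)+m\delta_{m+n,0}(X|Y)K .
\]
Here $X(m)=X\otimes t^m$, and long roots have square length $2$. We adjoin no
degree operator, because most of our modules have no grading.

Put $\g_{\ge N}=\sg\otimes t^N\C[t]$. A $\g$-module is \emph{smooth} if each
of its vectors is killed by some $\g_{\ge N}$. It has \emph{level} $k$ if $K$
acts by $k$. Smooth modules of level $k$ are the same as modules over the
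vacuum vertex algebra $V_k$.

At the critical level $k=-h\che$, the center $\z$ of $V_k$ is freely generated,
as a differential algebra, by vectors $p_1,\dots,p_l$ of weights $d_i$ with
symbols $P_i$ \cite{FF,F}. Write
\[
Y(p_i,t)=\sum_{n\in\Z}p_{i,n}t^{-n-d_i}.
\]
A smooth module has \emph{central character} $\chi$ if each $p_{i,n}$ acts by a
scalar $\chi_{i,n}$. The Laurent series $\chi_i(t)=\sum_n\chi_{i,n}t^{-n-d_i}$
are then the coordinates of an oper on the punctured disc for the Langlands
dual algebra ${}^L\sg$. By Dixmier's form of Schur's lemma, every irreducible
smooth module has a central character.

\subsection{}
Several families of modules at the critical level are well understood. For a
generic highest weight, the irreducible character is the product over the real
roots predicted by Kac and Kazhdan \cite{KK} (see \cite{F}). For other highest
weights that product is an upper bound.

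Arakawa \cite{A} computed the characters of the irreducible highest weight
modules that are integrable over $\sg$. He also showed that the corresponding
categories with a fixed graded central character are semisimple. Frenkel and
Gaitsgory treated all opers without monodromy \cite{FG3,FG4}. The restricted
category $\mathcal O$ is studied in \cite{AF}, and the modules whose oper is
regular on the disc are described in \cite{FG1,RY}.

We shall use one case of these results \cite[Theorem 6.3]{FG1},
\cite[Theorem 1]{A}. The quotient $\Lc$ of the critical vacuum module by the
vectors $p_i$ is irreducible, and its graded dimension is
\begin{equation}\label{eq:vac}
\ch\Lc=\Phi(q)^{|\bar\Delta|}\prod_{i=1}^l\prod_{n=1}^{d_i-1}\frac1{1-q^n},
\qquad \Phi(q)=\prod_{n\ge1}\frac1{1-q^n}.
\end{equation}

\subsection{}
Each of these works assumes an integrability condition or a restriction on the
oper. The local geometric Langlands program \cite{FG2} concerns the category of
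\emph{all} smooth modules with an \emph{arbitrary} central character, viewed as
a counterpart of the smooth representations of a $p$-adic group. A basic
theorem of Bernstein \cite{B2} says that the finitely generated representations
of such a group are Noetherian.

For $\g$ the analogous statement does not follow from general ring theory. The
algebra $U(\g)$ is not Noetherian. The Weyl modules at the critical level are
not Noetherian either, being free over polynomial rings in infinitely many
variables \cite{A,FG3}. If the central character is fixed, the classical limit
is governed by the arc space of the nilpotent cone, which is again not
Noetherian. We know of no earlier chain condition for general smooth modules,
at any level.

\subsection{}
Our main result is the following. Krull dimension is meant in the sense of
Gabriel and Rentschler.

\begin{Th}\label{Th:main}
Let $M$ be a finitely generated smooth $\g$-module of critical level on which
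the operators $p_{i,n}$ generate a finite-dimensional algebra. Then every
submodule of $M$ is finitely generated, and $M$ has finite Krull dimension.
\end{Th}

Thus for every oper $\chi$, with any irregular singularity, the smooth modules
with central character $\chi$ form a locally Noetherian category. In particular
each irreducible module is defined by $\chi$, a vanishing condition
$\g_{\ge N}m=0$ on a generator $m$, and finitely many further relations.

The proof rests on an estimate for characters. Let $N\ge1$, and let $M$ be
generated by vectors $m_1,\dots,m_r$ killed by $\g_{\ge N}$. Let $M_{\le d}$ be
the span of the vectors
\begin{equation}\label{eq:filt}
X_1(n_1)\cdots X_s(n_s)m_i,\qquad n_j<N,\quad \sum_j(N-n_j)\le d .
\end{equation}
This space is finite-dimensional, and we set
\[
\ch M=\sum_{d\ge0}\dim(M_{\le d}/M_{\le d-1})\,q^d .
\]
Inequalities between such series refer to their values at real $q\in(0,1)$. The
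space $\gr M$ is a module over the ring of functions on the arc space
$J_\infty\sg=\sg[[t]]$; see \S\ref{ss:filt}.

\begin{Th}\label{Th:char}
There is a constant $c$, depending only on $\sg$ and $N$, with the following
property. Let $M\neq0$ be as above, of critical level and with a central
character. Then:
\begin{enumerate}
\item $(1-q)^c\ch\Lc\le\ch M\le r\ch\Lc$ for all $q$ close to $1$.
\item The space of $\g_{\ge N}$-invariants in $M_{\le d}$ has dimension
$O(d^c)$.
\item The support of $\gr M$ consists of nilpotent arcs, and at least one of
them is regular as an element of $\sg((t))$.
\end{enumerate}
\end{Th}

So every irreducible smooth module at the critical level has the growth of the
Kac--Kazhdan product, up to a power of $1-q$.

The method also applies away from the critical level. By \cite{GK}, the vertex
algebra $V_k$ is simple whenever $k+h\che\notin\mathbb Q_{\ge0}$.

\begin{Th}\label{Th:noncrit}
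Suppose that $V_k$ is simple. Then every finitely generated smooth module $M$
of level $k$ is Noetherian and has finite Krull dimension. If $M\ne0$, there are
integers $e\ge1$ and $j\ge0$, with $j$ bounded in terms of $\sg$ and $N$, such
that
\[
\ch M\sim e\,(1-q)^j\,\Phi(q)^{\dim\sg}\qquad(q\to1).
\]
\end{Th}

These theorems do not give exact characters. They also leave open the
non-critical levels at which $V_k$ is not simple.

\subsection{}
The proof has three steps.

The first is a lower bound for the character of any non-zero module, in the
spirit of Bernstein's inequality for $D$-modules \cite{B1}. It is a
quantitative form of the familiar fact that a field of a simple vertex algebra
kills no non-zero vector (cf.\ \cite[Proposition 11.9]{DL}).

The second is commutative algebra. An ideal in a polynomial ring with
infinitely many variables is finitely generated up to an error that is smaller
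than this lower bound. These two steps prove Theorem \ref{Th:noncrit}.

At the critical level the lower bound involves only $\dim\sg-l$ variables in
each degree. The third step supplies the missing $l$ variables by moving the
oper along Hamiltonian flows. The operators we use for this come from Hayashi's
Poisson bracket \cite{H} and from the renormalized enveloping algebra of
Beilinson and Drinfeld \cite{BD}; see also \cite{FG1,FG2}. The control of these
flows follows the argument for Malgrange's formal index theorem \cite{Ma}.

\section{Growth, Hamiltonian flows and the chain condition}

In this section $N\ge1$ is fixed, and the level $k$ is either critical or such
that $V_k$ is simple. We write $L$ for the simple graded quotient of $V_k$. Thus
$L=\Lc$ in the first case and $L=V_k$ in the second.

\subsection{Filtered modules}\label{ss:filt}
Let $\K$ be a field containing $\C$. A \emph{filtered module} is a module $M$
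of level $k$ over $\K$, with an exhaustive filtration by finite-dimensional
subspaces
\[
0=M_{\le-1}\subset M_{\le0}\subset M_{\le1}\subset\cdots,
\]
such that $X(n)M_{\le d}\subset M_{\le d+N-n}$ for all $X\in\sg$ and $n\in\Z$.
Such a module is smooth. Its character is
\begin{equation}\label{eq:ch}
\ch M=\sum_d\dim_\K(M_{\le d}/M_{\le d-1})\,q^d
=(1-q)\sum_d\dim_\K M_{\le d}\;q^d .
\end{equation}
Subquotients carry the induced filtrations, and $\ch$ is additive. An operator
has \emph{degree at most $a$} if it maps each $M_{\le d}$ into $M_{\le d+a}$.

Let $\V$ be the module of level $k$ generated by a vector $v$ subject only to
$\g_{\ge N}v=0$. Filter it by \eqref{eq:filt}. For $n\ge N$, commuting $X(n)$ to
the right shows, by induction on the number of factors, that $X(n)$ has degree
at most $-n$. So $\V$ is a filtered module, and these $X(n)$ act by zero on
$\gr\V$.

Interchanging two adjacent factors in \eqref{eq:filt} changes the vector by
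terms of smaller degree. The PBW theorem therefore gives
\[
\gr\V=S:=\C[J_\infty\sg],\qquad \ch S=\Phi^{\dim\sg}.
\]
Here the symbol of $X(N-1-m)$ is the function $\sum_jA_jt^j\mapsto(X|A_m)$,
which has degree $m+1$. If $M\subset\V$ is a submodule, then $\gr M$ is a graded
ideal of $S$. Every finitely generated smooth module is a quotient of some
$\V^{\oplus r}$ for $N$ large enough.

We need two properties of vertex operators. Let $a\in V_k$ be a monomial
$X_1(-n_1)\cdots X_{s'}(-n_{s'})|0\rangle$ of weight $D$, with $s'\le s$. The
coefficient of $x^j$ in $Y(a,x)$ is a locally finite sum of products of $s'$
currents whose indices add up to $-D-j$. Hence on any filtered module
\begin{equation}\label{eq:deg}
\text{the coefficient of $x^j$ in $Y(a,x)$ has degree at most $D+j+Ns$.}
\end{equation}
Secondly, for $f\in\C[t,t^{-1}]$ and $a,a'\in V_k$ we have the commutator
formula
\begin{equation}\label{eq:comm}
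\bigl[\operatorname{Res}_t f(t)Y(a',t),\,Y(a,x)\bigr]
=\sum_{j\ge0}\frac{f^{(j)}(x)}{j!}\,Y(a'_{(j)}a,x).
\end{equation}

\subsection{The simple vacuum module}
Let $L=\bigoplus_DL_D$ be the weight decomposition. Each $L_D$ carries a
non-degenerate invariant form, for which the adjoint of $X(n)$ is $-X(-n)$. Let
$L_{D,s}\subset L_D$ be spanned by the monomials with at most $s$ factors, and
let $r_{D,s}$ be the rank of the form on $L_{D,s}$. Then
\begin{equation}\label{eq:rank}
r_{D,s}\ge\dim L_D-2\dim(L_D/L_{D,s}).
\end{equation}

Put $\Theta(q,\zeta)=\sum_{D,s}\dim(L_{D,s}/L_{D,s-1})q^D\zeta^s$. If $V_k$ is
simple, then $\Theta=\prod_{n\ge1}(1-\zeta q^n)^{-\dim\sg}$.

At the critical level we use the following result of Eisenbud and Frenkel
\cite[Appendix]{Mu}: the coefficients of the series $P_i(A(t))$ form a regular
sequence in $S$. They define the arc space $J_\infty\cN$ of the nilpotent cone
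$\cN$. It follows that the associated graded space of $\Lc$ for the PBW
filtration is $\C[J_\infty\cN]$, and that
\[
\Theta(q,\zeta)=\prod_{n\ge1}(1-\zeta q^n)^{-\dim\sg}\,
\prod_{i=1}^l\prod_{n\ge d_i}(1-\zeta^{d_i}q^n).
\]

\begin{Lem}\label{Lem:rank}
Put $\ep=1-q$, $A=2\dim\sg+2$ and $s=\lceil A\ep^{-1}\log\ep^{-1}\rceil$. If
$\ep$ is small enough, then
\[
\sum_{D\le\ep^{-3}}r_{D,s}\,q^D\ge\tfrac14\ch L .
\]
\end{Lem}

\begin{proof}
We have
\[
\prod_{n\ge1}\frac{1-q^n}{1-q^{n-1/2}}
\le2\prod_{n\ge2}\frac{1-q^n}{1-q^{n-1}}=\frac2\ep .
\]
The extra factors in the critical case stay positive and decrease when $\zeta$
goes from $1$ to $q^{-1/2}$. So in both cases
$\Theta(q,q^{-1/2})\le(2/\ep)^{\dim\sg}\ch L$. Since
$q^{s/2}\le e^{-\ep s/2}\le\ep^{\dim\sg+1}$, for small $\ep$ we get
\[
\sum_D\dim(L_D/L_{D,s})\,q^D\le q^{s/2}\,\Theta(q,q^{-1/2})
\le2^{\dim\sg}\ep\ch L\le\tfrac14\ch L .
\]
Next, $\log\Phi(q^{1/2})=O(1/\ep)$, and therefore
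\[
\sum_{D>\ep^{-3}}\dim L_D\;q^D\le q^{\ep^{-3}/2}\,\Phi(q^{1/2})^{\dim\sg}
\le\exp\bigl(-\tfrac12\ep^{-2}+O(1/\ep)\bigr).
\]
This is at most $\frac14\le\frac14\ch L$ for small $\ep$. Now apply
\eqref{eq:rank}.
\end{proof}

\subsection{A lower bound for characters}

\begin{Pro}\label{Pro:lower}
There are $c\in\Z_{>0}$ and $\ep_0>0$, depending only on $\sg$ and $N$, with the
following property. Let $M$ be a filtered module over any field $\K\supset\C$,
and let $E$ be its space of $\g_{\ge N+1}$-invariants. If $0<\ep=1-q<\ep_0$,
then
\[
\ch M\ge\ep^{\,c}\,\dim_\K(E\cap M_{\le1/\ep})\,\ch L .
\]
In particular, if $M\neq0$ then $\ch M\ge(1-q)^c\ch L$ for all $q$ close to $1$.
\end{Pro}

\begin{proof}
Fix $D$, $s$ and an integer $b\ge0$. Put $r=r_{D,s}$ and $E_b=E\cap M_{\le b}$.
By the definition of $r$, there are monomials $a_1,\dots,a_r\in V_k$ of weight
$D$, and monomials $y_1,\dots,y_r\in U(\g_{\ge1})$ that lower the weight by $D$,
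with the following properties. Each has at most $s$ factors, and the matrix
defined by $y_ja_i=\gamma_{ji}|0\rangle$ is invertible.

For $y=X_1(n_1)\cdots X_{s'}(n_{s'})$, where $n_j\ge1$ and $\sum n_j=D$, put
\[
y^x=\bigl(X_1\otimes t^{N+1}(t-x)^{n_1}\bigr)\cdots
\bigl(X_{s'}\otimes t^{N+1}(t-x)^{n_{s'}}\bigr)\in U(\g_{\ge N+1})[x].
\]
Let $m\in E$, and let $a$ have weight $D$. Each factor of $y^x$ kills $m$. The
Taylor expansion of $t^{N+1}(t-x)^n$ at $t=x$ begins with $x^{N+1}(t-x)^n$. By
\eqref{eq:comm}, $y^xY(a,x)m$ is therefore a combination of the series
\[
Y\bigl(X_1(j_1)\cdots X_{s'}(j_{s'})a,\,x\bigr)m,\qquad j_\nu\ge n_\nu .
\]
Such a term vanishes if $\sum j_\nu>D$. Only $j_\nu=n_\nu$ survives, and we
obtain
\begin{equation}\label{eq:return}
y_j^x\,Y(a_i,x)m=x^{(N+1)s_j}\gamma_{ji}\,m,
\end{equation}
where $s_j\le s$ is the number of factors of $y_j$.

Take $m_1,\dots,m_r\in E_b$, and suppose that $\sum_iY(a_i,x)m_i$ lies in
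$x^{(N+1)s+1}M[[x]]$. The operators $y_j^x$ preserve this space. So
\eqref{eq:return} gives $\sum_i\gamma_{ji}m_i=0$ for all $j$, and all the $m_i$
vanish. Hence $(m_1,\dots,m_r)$ is determined by the coefficients of $x^j$, for
$j\le(N+1)s$, in $\sum_iY(a_i,x)m_i$.

Put $B=b+(2N+1)s$. By \eqref{eq:deg} these coefficients lie in $M_{\le D+B}$,
and they vanish for $j<-(b+D+Ns)$. At most $D+B+1$ values of $j$ remain. Thus
\begin{equation}\label{eq:count}
r_{D,s}\dim E_b\le(D+B+1)\dim M_{\le D+B}.
\end{equation}

Now take $b=\lfloor1/\ep\rfloor$, and take $s$ as in Lemma \ref{Lem:rank}.
Multiply \eqref{eq:count} by $q^D$ and sum over $D\le\ep^{-3}$. For small $\ep$
we have $B+1\le\ep^{-3}$. Lemma \ref{Lem:rank} and \eqref{eq:ch} give
\[
\tfrac14\dim E_b\,\ch L\le2\ep^{-4}q^{-B}\ch M .
\]
For small $\ep$ we also have $q^{-B}\le e^{2\ep B}\le e^2\ep^{-4A(2N+1)}$. This
proves the inequality with $c=4A(2N+1)+5$.

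The operators in $\g_{\ge N+1}$ have negative degree, so the lowest non-zero
piece of the filtration lies in $E$. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{Th:char}}
Let $k=-h\che$. By \eqref{eq:deg}, the operator $p_{i,n}$ has degree at most
$Nd_i-n$. For $n\le(N-1)d_i$ this bound is positive, and $p_{i,n}$ acts on
$\gr\V$ as multiplication by the coefficient of $t^{(N-1)d_i-n}$ in
$P_i(A(t))$. Indeed, the terms of $p_i$ with fewer than $d_i$ currents have
smaller degree.

The $p_{i,n}$ act on $M$ by scalars. So $\gr M$ is a quotient of
$\C[J_\infty\cN]^{\oplus r}$, and $\ch M\le r\ch\Lc$. Proposition
\ref{Pro:lower} gives the lower bound in (1). With $\ep=1/d$, the same
proposition and the upper bound give (2).

It remains to find the regular arc in (3). Let $\fd$ be the ideal of the
non-regular locus in $\cN$. The variety $\cN$ is a normal complete intersection
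with rational singularities. Hence the pair $(\cN,\fd^{\eta})$ is log canonical
for some $\eta>0$. By inversion of adjunction for complete intersections
\cite{EM}, so is the pair $(\sg,I_\cN^{\,l}\cdot\fd^{\eta})$.

The description of log canonical pairs by contact loci \cite{ELM} now gives the
following, for all $m\ge e$. The $m$-jets of $\cN$ along which $\fd$ vanishes to
order at least $e$ have codimension at least $l(m+1)+\eta e$ in $J_m\sg$. They
therefore have codimension at least $\eta e$ in the complete intersection
$J_m\cN$.

Given $j$, choose $e\ge j/\eta$. Take finitely many homogeneous equations for
this contact condition, and raise them to powers of a common degree. Then $j$
very general linear combinations $f_1,\dots,f_j$ of these powers form a regular
sequence in $\C[J_m\cN]$ for every $m\ge e$. So they form a regular sequence in
$\C[J_\infty\cN]$.

Suppose that no arc in the support of $\gr M$ is regular in $\sg((t))$. The
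Nullstellensatz holds for countably generated $\C$-algebras, so suitable powers
of $f_1,\dots,f_j$ kill $\gr M$. Hence $\ch M=O((1-q)^j\ch\Lc)$. For $j>c$ this
contradicts (1). \qed

\subsection{Ideals in infinitely many variables}

\begin{Lem}\label{Lem:ideal}
Let $\fa\subset S$ be a graded ideal and let $j\ge0$. There is a finitely
generated graded ideal $\fb\subset\fa$ such that
\[
\ch(\fa/\fb)=O\bigl((1-q)^j\ch S\bigr)\qquad(q\to1).
\]
Moreover, $\ch\fa/\ch S$ has an asymptotic expansion in powers of $1-q$ with
integer coefficients.
\end{Lem}

\begin{proof}
A finitely presented graded $S$-module has the form $X=X_0\otimes_{S_0}S$, where
$S_0$ is the polynomial ring on finitely many of the variables. Its finitely
generated graded submodules are again finitely presented. A finite free
resolution of $X_0$ shows that $\kappa_X=\ch X/\ch S$ lies in $\Z[q,q^{-1}]$.
The order of vanishing of $\kappa_X$ at $q=1$ is the codimension of the support
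of $X_0$, which we call the codimension of $X$.

If $X$ has codimension at least $j$, let $e_j(X)$ be the value of
$\kappa_X/(1-q)^j$ at $q=1$. This is a non-negative integer. It is additive in
exact sequences, and it vanishes exactly when the codimension exceeds $j$.

Let $X^{(j)}$ be the sum of the finitely generated graded submodules of $X$ of
codimension at least $j$. Adjoining variables only extends the associated
primes. So $X^{(j)}=X_0^{(j)}\otimes_{S_0}S$. In particular $X^{(j)}$ is
finitely presented and has codimension at least $j$.

We show by induction on $j$ that $\fa/\fb\subset(S/\fb)^{(j)}$ for some finitely
generated graded $\fb\subset\fa$. For $j=0$ take $\fb=0$.

Suppose that $\fb$ works for $j$. For finitely generated graded ideals $\fb'$
with $\fb\subset\fb'\subset\fa$, the integers $e_j(\fb'/\fb)$ are bounded by
$e_j((S/\fb)^{(j)})$. Choose $\fb'$ for which this integer is largest. For any
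homogeneous $f\in\fa$, additivity gives $e_j((\fb'+Sf)/\fb')=0$. Hence
$\fa/\fb'\subset(S/\fb')^{(j+1)}$, which completes the induction.

The estimate follows. It also gives $\ch\fa/\ch S=\kappa_\fb+O((1-q)^j)$ for
every $j$, which is the last assertion.
\end{proof}

\begin{Pro}\label{Pro:chain}
Let $\mathcal L$ be a set of submodules of $\V$ with a least and a greatest
element, and let $c\in\Z_{\ge0}$. Suppose that, for each pair $M\subsetneq M'$
in $\mathcal L$,
\begin{equation}\label{eq:gap}
\ch(M'/M)\ge(1-q)^c\ch S\qquad\text{for all $q$ close to $1$.}
\end{equation}
Then the poset $\mathcal L$ satisfies the ascending chain condition and has
Krull dimension at most $c$.
\end{Pro}

\begin{proof}
Let $M_1\subset M_2\subset\cdots$ be a chain in $\mathcal L$. Apply Lemma
\ref{Lem:ideal} to $\fa=\bigcup_n\gr M_n$ with $j=c+1$. The resulting ideal
$\fb$ lies in $\gr M_n$ for some $n$. For $n'\ge n$ we then have
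\[
\ch(M_{n'}/M_n)\le\ch(\fa/\fb)=O\bigl((1-q)^{c+1}\ch S\bigr).
\]
By \eqref{eq:gap}, $M_{n'}=M_n$.

Now let $M\subsetneq M'$ in $\mathcal L$. Lemma \ref{Lem:ideal} and
\eqref{eq:gap} give $\ch(M'/M)\sim e(1-q)^j\ch S$, with integers $e\ge1$ and
$0\le j\le c$. Consider a descending chain between $M'$ and $M$. By additivity,
at most $e$ of its non-zero factors have exponent $j$, and the others have a
larger exponent. Descending induction on $j$ shows that the interval $[M,M']$
has Krull dimension at most $c-j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:noncrit}]
Here $\ch L=\ch S$. By Proposition \ref{Pro:lower}, the set of all submodules of
$\V$ satisfies \eqref{eq:gap}. So $\V$ is Noetherian of finite Krull dimension,
and the same holds for every quotient $M$ of $\V^{\oplus r}$.

A graded submodule of $S^{\oplus r}$ has a finite filtration whose factors are
graded ideals. By Lemma \ref{Lem:ideal}, $\ch M/\ch S$ therefore has an
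expansion in powers of $1-q$ with integer coefficients. If $M\ne0$, Proposition
\ref{Pro:lower} shows that some coefficient of index at most $c$ is non-zero.
\end{proof}

\subsection{Hamiltonian operators}
From now on $k=-h\che$ and $V=V_k$. Let $\cZ\subset\End_\g(\V)$ be the algebra
generated by the $p_{i,n}$. An element of $\cZ$ of negative degree kills $v$,
and hence is zero. In particular $p_{i,n}=0$ for $n>Nd_i$. So $Y(a,t)$ lies in
$\cZ((t))$ for every $a\in\z$.

Replace the level by $-h\che+\hbar$, with $\hbar$ an indeterminate. PBW bases
identify the resulting modules with $V[\hbar]$ and $\V[\hbar]$. Since $p_i$ is
central at $\hbar=0$, we may define
\[
\{p_i,a\}_j=\hbar^{-1}(p_i)_{(j)}a\big|_{\hbar=0}\qquad(a\in V,\ j\ge0).
\]
For $a\in\z$ this vector lies in $\z$. These operations give the Poisson
structure of $\z$ \cite{H,FF,F}.

For $n>Nd_i$ the operator $p_{i,n}$ on $\V[\hbar]$ vanishes modulo $\hbar$. So
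we may also define
\[
T_{i,n}=\hbar^{-1}p_{i,n}\big|_{\hbar=0}\in\End_\C(\V).
\]
It has degree at most $Nd_i-n<0$. Formula \eqref{eq:comm} gives
\begin{equation}\label{eq:T}
[T_{i,n},Y(a,t)]=\sum_{j\ge0}\frac{\partial_t^j\bigl(t^{n+d_i-1}\bigr)}{j!}\,
Y(\{p_i,a\}_j,t)\qquad(a\in V).
\end{equation}
Thus $\ad T_{i,n}$ is a locally nilpotent derivation of $\cZ$.

\begin{Lem}\label{Lem:perm}
For $\tau\in\C$, the operator $e^{\tau T_{i,n}}$ permutes the $\g$-submodules of
$\V$.
\end{Lem}

\begin{proof}
Write $T=T_{i,n}$. By \eqref{eq:T}, each $(\ad T)^jX(m)$ is a finite sum of
modes of fields of $V$. So it preserves every submodule. Its degree is at most
$N-m-j$, so on a given vector only finitely many of these operators are
non-zero. Hence $e^{-\tau T}X(m)e^{\tau T}$ preserves every submodule.
\end{proof}

Fix a central character $\chi$ for which
\[
\V(\chi)=\V\Big/\sum_{i,n}(p_{i,n}-\chi_{i,n})\V
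\]
is non-zero. Then $\chi$ is a homomorphism $\cZ\to\C$. Let
$\mathcal D=\C((t))[\partial_t]$, and define an $l\times l$ matrix $\Pi$ over
$\mathcal D$ by
\[
\Pi_{ji}=\sum_{m\ge0}\frac1{m!}\,\chi\bigl(Y(\{p_i,p_j\}_m,t)\bigr)\,\partial_t^m .
\]

\begin{Lem}\label{Lem:Pi}
There are a matrix $\Pi'$ over $\mathcal D$ and a non-zero operator
$\Lambda\in\mathcal D$ such that $\Pi'\Pi=\Lambda\cdot\mathrm{Id}$.
\end{Lem}

\begin{proof}
The vector $\{p_i,p_j\}_m$ has weight $d_i+d_j-m-1$. So
\[
\Pi_{ji}=\beta_{ji}\,\partial_t^{d_i+d_j-1}+\text{terms of lower order},
\]
where the constants $\beta_{ji}$ do not depend on $\chi$. For $\chi=0$ there are
no terms of lower order. We first show that the matrix $(\beta_{ji})$ is
invertible.

We use the following results of Feigin and Frenkel \cite{FF},
\cite[Chapter 8]{F}. The $p_i$ are coordinates on the space of ${}^L\sg$-opers.
The Miura transformation sends a series $u(t)$ with values in the Cartan
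subalgebra of ${}^L\sg$ to the gauge class of $\partial_t+f+u(t)$, where $f$ is
the sum of the negative simple root vectors. This transformation is Poisson,
when the $u(t)$ are given the Poisson operator $\Gamma\partial_t$ for a suitable
invertible constant matrix $\Gamma$.

Let $J(\partial_t)$ be the linearization of the Miura transformation at $u=0$.
It has constant coefficients. For $\chi=0$ we get
$\Pi=J(\partial_t)\,\Gamma\partial_t\,J(-\partial_t)^{\mathsf T}$.

Suppose that $J(\xi)h=0$ with $\xi\neq0$. Then $he^{\xi t}$ is an infinitesimal
gauge transformation of $\partial_t+f$. So $h=(\xi+\ad f)X$ for some $X$ in the
span of the positive root vectors of ${}^L\sg$. The component of $X$ of greatest
height must be killed by $\xi$. Hence $X=0$ and $h=0$. Thus $J(\pm1)$ are
invertible, and so is $(\beta_{ji})$.

Return to a general $\chi$. Suppose that $\sum_ja_j\Pi_{ji}=0$ for all $i$, with
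$a_j\in\mathcal D$ not all zero. Let $m=\max_j(\ord a_j+d_j)$, and let $\bar a_j$
be the coefficient of $\partial_t^{m-d_j}$ in $a_j$. The coefficient of
$\partial_t^{m+d_i-1}$ in the relation is $\sum_j\bar a_j\beta_{ji}$. These sums
cannot all vanish, which is a contradiction.

So $\Pi$ is invertible over the skew field of fractions of the Ore domain
$\mathcal D$. Take for $\Lambda$ a common left denominator of the entries of
$\Pi^{-1}$, and put $\Pi'=\Lambda\Pi^{-1}$.
\end{proof}

\subsection{Moving the oper}
Put $d_{\max}=\max_id_i$. Let $n_0>Nd_{\max}$ be an integer, to be chosen below,
and let
\[
R=\C[\tau_{i,n}\,;\ 1\le i\le l,\ n\ge n_0].
\]
Enumerate the pairs $(i,n)$, and form the ordered product
\[
g(\tau)=\prod_{i,\ n\ge n_0}\exp(\tau_{i,n}T_{i,n}).
\]
Every factor preserves $\V_{\le d}\otimes R$, and almost all of them act
trivially on it. So $g(\tau)$ is an $R$-linear automorphism of $\V\otimes R$.
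Conjugation by $g(\tau)$ preserves $\cZ\otimes R$.

Let $\pi:\V\to\V(\chi)$ be the projection. Define
\begin{align*}
\rho&:\V\to\V(\chi)\otimes R, & \rho(w)&=\pi\bigl(g(\tau)w\bigr),\\
\sigma&:\cZ\to R, & \sigma(z)&=\chi\bigl(g(\tau)\,z\,g(\tau)^{-1}\bigr).
\end{align*}
Then $\sigma$ is an algebra homomorphism, and
\begin{equation}\label{eq:rho}
\rho(zw)=\sigma(z)\rho(w)\qquad(z\in\cZ,\ w\in\V).
\end{equation}

\begin{Lem}\label{Lem:coord}
For $n_0$ large enough, there are an integer $C\ge0$ and elements
$z_{i,n}\in\cZ$, for $n\ge n_0$, such that $z_{i,n}$ has degree at most $n+C$
and
\[
\sigma(z_{i,n})\in\tau_{i,n}+\C[\tau_{j,m}\,;\ m<n].
\]
In particular the $\sigma(z_{i,n})$ freely generate the algebra $R$.
\end{Lem}

\begin{proof}
Write $\Lambda=\sum_{j\ge b}t^j\lambda_j(t\partial_t)$, where the $\lambda_j$ are
polynomials and $\lambda=\lambda_b\neq0$. Let $z'_{i,n}\in\cZ$ be the coefficient
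of $t^{\,n+d_i-1+b}$ in
\[
\sum_j\Pi'_{ij}\bigl(Y(p_j,t)-\chi_j(t)\bigr).
\]
The coefficient of $t^m$ in $Y(p_j,t)$ has degree at most $m+(N+1)d_j$. The
operators $\Pi'_{ij}$ lower exponents of $t$ by a bounded amount. So $z'_{i,n}$
has degree at most $n+C$, for some $C\ge0$ independent of $n$ and $n_0$.

Choose $n_0>C+2Nd_{\max}$, and so large that $\lambda(m)\ne0$ for all integers
$m\ge n_0$. We examine the terms of $\sigma(z'_{i,n})$ according to their degree
in the variables $\tau$.

The constant term is $\chi(z'_{i,n})=0$.

For the linear part, put $\xi_i(t)=\sum_{n\ge n_0}\tau_{i,n}t^{n+d_i-1}$. By
\eqref{eq:T}, the linear part of $\sigma(Y(p_j,t))$ is $(\Pi\xi)_j$. By Lemma
\ref{Lem:Pi}, the linear part of $\sigma(z'_{i,n})$ is then the coefficient of
$t^{\,n+d_i-1+b}$ in $\Lambda\xi_i$. This is $\lambda(n+d_i-1)\tau_{i,n}$ plus a
linear combination of the $\tau_{i,m}$ with $m<n$.

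Finally, let a monomial $\tau_{j_1,m_1}\cdots\tau_{j_s,m_s}$ with $s\ge2$ occur.
Its coefficient is a multiple of the value of $\chi$ on an iterated commutator
of $z'_{i,n}$ with the $T_{j_\nu,m_\nu}$. That commutator has degree at most
$n+C-\sum_\nu(m_\nu-Nd_{\max})$, and this number must be non-negative. Each
summand is at least $n_0-Nd_{\max}>0$. Therefore
\[
m_\nu\le n+C+2Nd_{\max}-n_0<n\qquad\text{for every }\nu .
\]

So $z_{i,n}=z'_{i,n}/\lambda(n+d_i-1)$ has the required properties.
\end{proof}

Fix $n_0$ as in Lemma \ref{Lem:coord}. For a submodule $M\subset\V(\chi)$ put
\[
\widetilde M=\rho^{-1}(M\otimes R)\subset\V .
\]

\begin{Lem}\label{Lem:spread}
The space $\widetilde M$ is a $\g$-submodule of $\V$. For submodules
$M\subset M'$ of $\V(\chi)$, the map $\rho$ induces an isomorphism
\[
\widetilde M'/\widetilde M\cong(M'/M)\otimes R
\]
of $\cZ$-modules, where $\cZ$ acts on the right side through $\sigma$. Moreover,
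$M$ is determined by $\widetilde M$.
\end{Lem}

\begin{proof}
An element of $\V(\chi)\otimes R$ lies in $M\otimes R$ if and only if its values
lie in $M$ at all complex points $\tau$ with finitely many non-zero coordinates.
So $\widetilde M$ is the intersection of the spaces $g(\tau)^{-1}\pi^{-1}(M)$
over these points. Each of these spaces is a submodule by Lemma \ref{Lem:perm}.

The homomorphism $\sigma$ is surjective. By \eqref{eq:rho}, the image of $\rho$
is therefore an $R$-submodule of $\V(\chi)\otimes R$. This image generates
$\V(\chi)\otimes R$ over $R$, because $g(\tau)$ is an automorphism of
$\V\otimes R$. Hence $\rho$ is surjective, and the remaining assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{Th:main}}
We first show that the set of all $\widetilde M$ satisfies \eqref{eq:gap}. Let
$M\subsetneq M'$ be submodules of $\V(\chi)$, and put
$Q=\widetilde M'/\widetilde M$. By Lemma \ref{Lem:spread}, $Q$ is a non-zero
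free $R$-module. The action of $R$ comes from $\cZ$, so it commutes with $\g$.

Let $\K$ be the field of fractions of $R$, and put $Q_\K=Q\otimes_R\K$. Filter
$Q_\K$ by the $\K$-spans of the spaces $Q_{\le d}$. This is a non-zero filtered
module over $\K$. By Proposition \ref{Pro:lower} and \eqref{eq:vac},
\[
\ch Q_\K\ge(1-q)^c\,\Phi^{\dim\sg-l}\qquad\text{for all $q$ close to $1$.}
\]

Choose a basis $(w_\nu)$ of $Q_\K$ adapted to the filtration, such that a basis
vector of degree $d$ lies in $Q_{\le d}$. By Lemma \ref{Lem:coord}, the products
of the $w_\nu$ with the monomials in the $z_{i,n}$ are linearly independent over
$\C$. The element $z_{i,n}$ has degree at most $n+C$. Counting these products
and using \eqref{eq:ch}, we get
\[
\ch Q\ge\ch Q_\K\prod_{n\ge n_0}\frac1{(1-q^{n+C})^l}
\ge(1-q)^{\,c+l(n_0+C)}\,\Phi^{\dim\sg}.
\]
The exponent $c+l(n_0+C)$ does not depend on $M$ and $M'$. So \eqref{eq:gap}
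holds.

By Lemma \ref{Lem:spread}, the map $M\mapsto\widetilde M$ is an isomorphism of
the poset of submodules of $\V(\chi)$ onto its image. Proposition
\ref{Pro:chain} now shows that $\V(\chi)$ is Noetherian and has finite Krull
dimension. A finitely generated smooth module with central character $\chi$ is a
quotient of $\V(\chi)^{\oplus r}$ for suitable $N$ and $r$. So it has the same
two properties.

Finally, let $M$ be as in Theorem \ref{Th:main}, and let $Z$ be the
finite-dimensional algebra generated by the $p_{i,n}$ on $M$. Choose a chain of
ideals $Z=Z_0\supset Z_1\supset\dots\supset Z_m=0$ with one-dimensional
quotients. Each $Z_jM/Z_{j+1}M$ is a quotient of $M$ and has a central
character. So $M$ is a finite extension of Noetherian modules of finite Krull
dimension, and the theorem follows. \qed

\end{document}
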